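# Kronecker projection maintenance without a common eigenbasis, and dense semidefinite programming below $mn^{2.5}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Song, Yang, Yang and Zhang maintain Kronecker projections when all weight matrices share an eigenbasis. We remove this assumption, improve the update time for $m\le n^{2-\Omega(1)}$, and add a sublinear-time query with an operator-norm guarantee. We then use this query to take long steps along the central path of an arbitrary semidefinite program (SDP). A dense SDP with $n\times n$ matrices and $n$ constraints is solved to accuracy $\delta$ in expected time $n^{3.25+o(1)}\log(1/\delta)$. The best previous exponent was $3.5$. For $m=n^\mu$ constraints, the improvement is polynomial whenever $5/8<\mu<2$.

## 1. Previous results and what is new

Throughout, $m=n^\mu$ with $0<\mu\le2$ fixed, and $O^*$ hides factors $n^{o(1)}$. We write $\|\cdot\|$ for the operator norm and $\langle X,Y\rangle=\operatorname{tr}X^\top Y$. As in [1–3], we count exact real operations and charge $O^*(n^\omega)$ for a symmetric eigendecomposition. All bounds, old and new, are evaluated with the current exponent $\omega\le9/4$ [5] and the rectangular bounds of [6].

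Let $A_1,\dots,A_m\in\mathbb R^{n\times n}$ be linearly independent, and let $\mathsf A$ have rows $\operatorname{vec}(A_i)$. For $W\succ0$, let $P_W$ be the orthogonal projection onto $\operatorname{span}\{W^{1/2}A_iW^{1/2}\}$. This is $\mathsf B^\top(\mathsf B\mathsf B^\top)^{-1}\mathsf B$ for $\mathsf B=\mathsf A(W^{1/2}\otimes W^{1/2})$. Put
$$d(V,W)=\|\log(V^{-1/2}WV^{-1/2})\|_F .$$

### Previous results

**Projection maintenance.** The main theorem of Song, Yang, Yang and Zhang [1, Theorem 1.2] maintains $P_{\widetilde W}$ for an $\varepsilon$-approximation $\widetilde W$ of a changing matrix $W$. It requires all weights to share one eigenbasis.

If consecutive weights are at distance at most $c$, their amortized update bound is at least $c\,\varepsilon^{-2}n^4$, for every $m$. A query with sketch dimension $q$ costs $n^{3+a}+n^2q$, where $a>0$ is a cutoff parameter, and has entrywise error $\widetilde O(\|h\|_F/\sqrt q)$. They show that the SDPs covered by their application are equivalent to linear programs, so they obtain no faster SDP solver.

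**Dense high-accuracy SDP.** The best known running times are:

- $\sqrt n\,(mn^2+m^\omega+n^\omega)$, by Jiang, Kathuria, Lee, Padmanabhan and Song [2];
- $\sqrt n\,(m^2+n^4)+m^\omega+n^{2\omega}$, by Huang, Jiang, Song, Tao and Zhang [3];
- $n^\omega+m^{3/2}n^2$ for $m\le n$, by Song and Zhang [4], under slightly different boundedness assumptions.

For $m\ge n$, each applicable bound is at least $mn^{5/2}$. This is the cost of reading the input in each of $\sqrt n$ iterations, which [2, §1.2.2–1.2.3] identifies as a barrier.

### New results

Define
$$N=m\,n^{2+\max\{1/4,\ \mu^2/8\}}\le mn^{5/2}.$$
This is the cost of rescaling each $A_i$ separately and forming their Gram matrix once.

**Theorem 1 (projection maintenance).** For $0<\varepsilon<1$, there is a data structure for arbitrary positive definite weights with the following operations. All inputs may be chosen adaptively.

**Init** takes time $O^*(N)$.

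**Update**$(W)$ returns $\widetilde W$ with $e^{-\varepsilon}\widetilde W\preceq W\preceq e^{\varepsilon}\widetilde W$. Any $T$ updates of total length $\ell=\sum_t d(W^{(t-1)},W^{(t)})$ take time
$$O^*\Big(Tn^{9/4}+\min\{T,\ell/\varepsilon\}\,mn^2+\frac{\ell}{\varepsilon}\cdot\frac N{\sqrt n}\Big).$$

**Query**$(h)$, for $h\in\mathbb R^{n\times n}$, returns any one of the following. Here $q\ge1$ is arbitrary.

- (a) The exact value $P_{\widetilde W}h$, in time $O^*(mn^2+n^{9/4})$.
- (b) An unbiased estimate $\hat z$ with $\mathbb E\|\hat z-P_{\widetilde W}h\|^2=O(n\log^2n/q)\,\|h\|_F^2$, in time $O^*(m^2+mq+n^{9/4})$.
- (c) An estimate with entrywise error $O(\sqrt{\log n/q})\,\|h\|_F$, in the same time as (b). The failure probability is $n^{-10}$ per operation.

Optionally, the structure also stores the $n^2\times n^2$ projection, formed at initialization. This adds $O^*(n^4\ell/\varepsilon)$ to the total update time, and (c) can then also be answered in time $O^*(n^2q+n^{9/4})$.

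With drift $c$ per step, the amortized update time is thus $O^*(n^{9/4}+c\,\varepsilon^{-1}mn^2)$. For example, take $m=n$, $q=n^{3/2}$ and constant $c,\varepsilon$. The update exponent falls from $4$ to $3$, and the query exponent from $3.5$ to $2.5$.

**Theorem 2 (general SDP).** Let $C,A_1,\dots,A_m$ be symmetric, with the $A_i$ linearly independent and $\mu\ge1/4$. Suppose that
$$\mathrm{OPT}=\max\{\langle C,X\rangle:\ \langle A_i,X\rangle=b_i\ \ \forall i,\ \ X\succeq0\}$$
is feasible, and that every feasible $X$ has $\|X\|\le\rho$ for a given $\rho$. For $0<\delta<1/2$, a Las Vegas algorithm outputs $X\succeq0$ with
$$\langle C,X\rangle\ge\mathrm{OPT}-\delta\rho\|C\|,\qquad \sum_i|\langle A_i,X\rangle-b_i|\le4n\delta\Big(\rho\sum_i\|A_i\|_1+\|b\|_1\Big),$$
where $\|A_i\|_1$ is the trace norm. Its expected time is
$$O^*\big((N+\sqrt m\,n^{21/8})\log(1/\delta)\big).$$
In particular, the time is $O^*(mn^{9/4}\log(1/\delta))$ for $n^{3/4}\le m\le n^{\sqrt2}$.

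The accuracy guarantee is the one used in [1–3]. The exponents of $n$ compare as follows.

| $\mu$ | $3/4$ | $1$ | $5/4$ | $3/2$ | $7/4$ | $2$ |
|---|---|---|---|---|---|---|
| Best of [2–4] | 3.125 | 3.5 | 3.75 | 4 | 4.438 | 4.5 |
| Theorem 2 | 3 | 3.25 | 3.5 | 3.782 | 4.133 | 4.5 |

**Limits.** At $\mu=2$ we remove the eigenbasis assumption but improve neither the update exponent nor the SDP exponent. For $\mu\le5/8$ we do not beat [4]. The formal theorem in [1] also allows random drift with a variance bound. For constant parameters that hypothesis gives $\mathbb E\ell=O(Tn^{1/4})$, so Theorem 1 improves its update bound for $\mu\le1.83$.

### Method and credit

The update procedure adapts the lazy updates of [7], the rank potential of [2] and the Woodbury update of [3]. The query samples both its input, as in [7], and its output. We sample the output in a Pauli basis, a device from matrix recovery [8].

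The solver uses Permenter's divergence and geodesic steps [9]. Its main new ingredient is a *clipped Newton step* (Section 4). This reduces the divergence from $r$ by a constant factor, using a saddle-point problem that need only be solved to relative accuracy about $1/r$. Such problems can be solved by sampling, as in [10, 11]. Taking $r\approx\sqrt n$ replaces $n^{1/4}$ short steps by the work of $n^{o(1)}$ passes over the input.

## 2. Tools

Let $\mathcal T(a,b,c)$ be the cost of multiplying an $a\times b$ matrix by a $b\times c$ matrix. Up to factors hidden by $O^*$, it is symmetric in its arguments, and inversion costs as much as square multiplication.

**Fact A** [6, Corollary 1.2]. The exponent of $\mathcal T(n,n^\gamma,n)$ is $2$ for $\gamma\le1/2$, and at most $1+\gamma+1/(4\gamma)$ for $\gamma\ge1/2$.

**Fact B** (a consequence of the Gel'fand–Naimark theorem [12, §III.4]). For $V,W\succ0$, the sorted vectors of logarithms of their eigenvalues are at Euclidean distance at most $d(V,W)$. Also, $d$ is a metric and is invariant under congruence.

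**Fact C** [13]. Independent centered random $n\times n$ matrices $S_i$ satisfy
$$\mathbb E\Big\|\sum_i S_i\Big\|^2\le O(\log n)\max\Big\{\Big\|\sum_i\mathbb ES_iS_i^\top\Big\|,\Big\|\sum_i\mathbb ES_i^\top S_i\Big\|\Big\}+O(\log^2n)\,\mathbb E\max_i\|S_i\|^2 .$$

**Fact D** (stochastic mirror-prox [11, Corollary 1], with the matrix entropy on each factor). Let $\phi$ be convex–concave on a product of two spectrahedra. Each is the set of trace-one positive semidefinite matrices of order $O(n)$ with a given block-diagonal structure. Suppose $\nabla\phi$ is $L$-Lipschitz from the trace norm to the operator norm. Suppose it has an unbiased oracle with mean squared operator-norm error at most $\sigma^2$. Then $O(T)$ oracle calls and matrix exponentials produce a point with expected duality gap
$$O\big(L\log n/T+\sigma\sqrt{\log n/T}\big).$$

**Lemma 3.** For $1\le k\le n$,
$$m\,\mathcal T(n,k,n)+\mathcal T(m,nk,m)=O^*\big(mn^2+N\sqrt{k/n}\big).$$

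*Proof.* Write $k=n^\gamma$. Rounding exponents to a finite grid makes Fact A uniform in $\gamma$.

If $\gamma\le1/2$, the first term is $O^*(mn^2)$. On $[1/2,1]$ we have
$$1+\gamma+\frac1{4\gamma}\le\frac94+\frac{\gamma-1}2,$$
because the left side is convex and equality holds at both ends.

Since $(1+\gamma)/\mu\ge1/2$, the second term has exponent at most
$$\mu+1+\gamma+\frac{\mu^2}{4(1+\gamma)}\le\mu+2+\frac{\mu^2}8+\frac{\gamma-1}2 .$$
Again the left side is convex. Equality holds at $\gamma=1$, and at $\gamma=0$ the inequality says $\mu^2\le4$. ∎

## 3. Proof of Theorem 1

We store:

- a factor $Z$ with $\widetilde W=ZZ^\top$;
- the matrices $B_i=Z^\top A_iZ$, which in this section form the rows of $\mathsf B$;
- $G=\mathsf B\mathsf B^\top$ and $G^{-1}$;
- the coefficients of every $B_i$ in two orthonormal bases, defined in §3.2. These take $O^*(mn^2)$ time to compute.

Init sets $Z=(W^{(0)})^{1/2}$. It costs $O^*(N)$ by Lemma 3 with $k=n$.

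Let $\Pi=\mathsf B^\top G^{-1}\mathsf B$. The matrix $O=\widetilde W^{-1/2}Z$ is orthogonal, and
$$P_{\widetilde W}h=O\,\Pi(O^\top hO)\,O^\top. \tag{1}$$
This proves (a).

### 3.1 Updates

Given $W$, diagonalize
$$Z^{-1}WZ^{-\top}=\sum_ie^{\gamma_i}u_iu_i^\top,$$
ordered so that $\sigma_i=|\gamma_i|$ is nonincreasing. Put $\sigma_i=0$ for $i>n$. If $\sigma_1\le\varepsilon$, change nothing.

Otherwise let $k_0=\#\{i:\sigma_i>\varepsilon\}$ and $L=\lfloor\log_2n\rfloor+1$. We have $\sigma_{k_0}>\varepsilon$ and $\sigma_{2^Lk_0}=0$. So some $j\in\{k_0,2k_0,\dots,2^{L-1}k_0\}$ satisfies
$$\sigma_j-\sigma_{2j}\ge\varepsilon/L,$$
and necessarily $j\le n$. Set $k=\min\{2j,n\}$ and perform a *refresh of rank $k$*:
$$M=I+\sum_{i\le k}(e^{\gamma_i/2}-1)u_iu_i^\top,\qquad Z\leftarrow ZM,\qquad B_i\leftarrow MB_iM .$$
The new sorted values are $\sigma_{i+2j}\le\varepsilon$. This proves the approximation guarantee.

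**Sum of the ranks.** Let $\Psi=\sum_i\sigma_i/\sqrt i$, which is initially zero. By Fact B and Cauchy–Schwarz, replacing $W$ by $W'$ raises $\Psi$ by at most $\sqrt{1+\ln n}\;d(W,W')$. A refresh lowers it by
$$\sum_i\frac{\sigma_i-\sigma_{i+2j}}{\sqrt i}\ge\sum_{i\le j}\frac{\sigma_j-\sigma_{2j}}{\sqrt i}\ge\frac{\varepsilon\sqrt{k/2}}L .$$
Hence
$$\sum_{\text{refreshes}}\sqrt k=O^*(\ell/\varepsilon). \tag{2}$$

**Cost of a refresh.** Updating the $B_i$ costs $O^*(m\mathcal T(n,k,n))$.

Let $J$ have as columns the at most $2nk$ vectors $u_i\otimes u_{i'}$ with $\min\{i,i'\}\le k$. Then $M\otimes M=I+J\Delta_1J^\top$ and $M^2\otimes M^2=I+J\Delta J^\top$, with $\Delta_1$ and $\Delta$ diagonal. The entries of $\mathsf Y=\mathsf BJ$ are the corresponding numbers $u_i^\top B_lu_{i'}$, so $\mathsf Y$ also costs $O^*(m\mathcal T(n,k,n))$.

The new Gram matrix is $G'=G+\mathsf Y\Delta\mathsf Y^\top$, and
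$$G'^{-1}=G^{-1}-G^{-1}\mathsf Y\,(I+\Delta\mathsf Y^\top G^{-1}\mathsf Y)^{-1}\Delta\mathsf Y^\top G^{-1}.$$
The inner matrix is invertible because its determinant is $\det G'/\det G$. Use this formula if $2nk\le m$, and invert $G'$ directly otherwise. Either way, the cost is $O^*(\mathcal T(m,nk,m))$.

By Lemma 3, a refresh costs $O^*(mn^2+N\sqrt{k/n})$. By (2), there are $O^*(\min\{T,\ell/\varepsilon\})$ refreshes. Summing with (2), and adding $O^*(n^{9/4})$ per call, gives the update bound.

If $\Pi$ is stored, its new value is
$$(M\otimes M)\big[\Pi-\Pi J(I+\Delta J^\top\Pi J)^{-1}\Delta J^\top\Pi\big](M\otimes M).$$
This costs $O^*(\mathcal T(n^2,nk,n^2))=O^*(n^4\sqrt k)$, by Lemma 3 with $\mu=2$. Now apply (2).

### 3.2 Sampled queries

By (1), it suffices to estimate $\Pi h$ and rotate the answer. Assume $\|h\|_F=1$. Pad the $B_i$ and $h$ with zeros so that $n$ is a power of two; truncating the answer increases neither error. We may assume $q\ge\max\{m,n\}$, because raising $q$ to this value stays within the claimed time.

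**Sampling the input.** Choose a position $e$ with probability $p_e=(h_e^2+n^{-2})/2$. Let $\xi$ have the single nonzero entry $h_e/p_e$, at position $e$. Then
$$\mathbb E\xi=h,\qquad\|\xi\|_F\le n,\qquad\mathbb E\langle F,\Pi\xi\rangle^2=\sum_e(\Pi F)_e^2\frac{h_e^2}{p_e}\le2\|F\|_F^2\quad\text{for all }F. \tag{3}$$

Let $h'$ be the average of $q$ independent copies of $\xi$. Compute $y=G^{-1}\mathsf Bh'$ in time $O(mq+m^2)$. This represents $z=\Pi h'=\sum_iy_iB_i$, which we do not form.

Summing (3) over an orthonormal basis of the range of $\Pi$ gives $\mathbb E\|\Pi\xi\|_F^2\le2m$. Hence
$$\mathbb E\|z\|_F^2\le1+2m/q\le3. \tag{4}$$

For a unit vector $a$, summing (3) over $F=e_ia^\top$ gives $\mathbb E\|(\Pi\xi)a\|_2^2\le2n$. The same holds for the transpose. So the summands $(\Pi\xi-\Pi h)/q$ have total matrix variance at most $2n/q$, and each has norm at most $(n+1)/q$. Since $q\ge n$, Fact C gives
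$$\mathbb E\|z-\Pi h\|^2=O(n\log^2n/q). \tag{5}$$

**Sampling the output.** Let $\{E_e\}$ be one of the stored orthonormal bases. Draw $q$ independent uniform indices $e_1,\dots,e_q$ and return
$$\hat z=\frac{n^2}q\sum_{l=1}^q\langle E_{e_l},z\rangle E_{e_l}.$$
Each coefficient is computed from $y$ in time $O(m)$. A fast transform then forms $\hat z$ in time $O^*(n^2)$. Clearly $\mathbb E[\hat z\mid z]=z$.

**Proof of (b).** Index rows and columns by $\mathbb F_2^{\log_2n}$, and use the real Pauli basis
$$(E_{a,c})_{i,j}=n^{-1/2}(-1)^{c\cdot j}\,\mathbf 1[i=j+a].$$
Changing to or from this basis takes $n$ Walsh–Hadamard transforms of length $n$. Each $\sqrt n\,E_{a,c}$ is a signed permutation matrix. Thus, for fixed $z$ and uniform $e$,
$$\mathbb E\big\|n^2\langle E_e,z\rangle E_e\big\|^2=n\|z\|_F^2 .$$

The $q$ centered summands $S_l$ of $\hat z-z$ therefore satisfy $\sum_l\mathbb E\|S_l\|^2\le4n\|z\|_F^2/q$. This bounds both quantities in Fact C. Combining with (4) and (5) proves (b).

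**Proof of (c).** Here the basis consists of the rows of the normalized Hadamard matrix of order $n^2$, with random column signs [14]. Draw the signs at Init and after each refresh, once $O$ is fixed.

Entry $(i,j)$ of the rotated answer is $\langle F_{ij},\hat z\rangle$, where $F_{ij}=O^\top e_ie_j^\top O$ has Frobenius norm one. By Hoeffding's inequality, with probability at least $1-n^{-11}$,
$$\langle E_e,F_{ij}\rangle^2=O(\log n)/n^2\quad\text{for all }e,i,j.$$
This event does not involve $h$. On it, (3) and (4) give
$$\operatorname{Var}\langle F_{ij},\hat z\rangle\le\frac2q+\frac{n^2}q\,\mathbb E\sum_e\langle E_e,F_{ij}\rangle^2\langle E_e,z\rangle^2=O(\log n/q).$$
The entrywise median of $O(\log n)$ independent rotated answers proves (c).

If $\Pi$ is stored, take any $q\ge1$ and form $z=\Pi h'$ directly in time $O(n^2q)$. By (3), each entry has variance at most $2/q$. Take medians as before.

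Every query uses fresh samples, so all guarantees hold for adaptive inputs. ∎

*Remark.* The other variant in [1], $\mathsf A(W\otimes I)$, has the same proof. Run the updates on $W^2$, set $B_i=A_iZ$, and multiply by $M$ and $O$ on the right only. The length $\ell$ is then measured on the squares, which doubles it for commuting weights.

## 4. The clipped Newton step

From now on, the $A_i$ and all matrix variables are symmetric. Symmetrizing the answer in Theorem 1(b) preserves its guarantee. Following [9], define
$$D(V,W)=\operatorname{tr}(V^{-1}W)+\operatorname{tr}(W^{-1}V)-2n .$$
It is invariant under congruence. Also $d(V,W)^2\le D(V,W)$, because $\ln^2\lambda\le\lambda+1/\lambda-2$.

**Setting.** Let $\eta=2^{-8}$. Let $P$ be an orthogonal projection on the symmetric matrices, and let $Q=\mathrm{Id}-P$. We know a matrix $V$ with $e^{-\eta}I\preceq V\preceq e^\eta I$. An unknown $W\succ0$ satisfies $D:=D(V,W)\le r$, where $r$ is known. Put
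$$x=W-V,\qquad s=W^{-1}-V^{-1},\qquad g=Px-Qs .$$
We assume that $g$, the Newton direction, is known. Note that
$$\langle x,s\rangle=-D,\qquad x\succeq-2I,\qquad s\succeq-2I. \tag{6}$$

The difficulty is that $\|g\|$ can be large, which forces a short step. We therefore correct $g$ using two positive semidefinite matrices of small trace. On
$$\mathcal K=\{(u,v):\ u,v\succeq0,\ \operatorname{tr}(u+v)\le12r\},$$
define
$$\begin{aligned}
w(u,v)&=g-Pu+Qv,\\
\Gamma(u,v)&=2\operatorname{tr}(u+v)-\langle g,u-v\rangle+\|Pu\|_F^2+\|Qv\|_F^2,\\
f(u,v)&=\Gamma(u,v)+\tfrac r{16}\|w(u,v)\| .
\end{aligned}$$
The function $f$ is convex and does not involve the unknown $W$ except through $g$. We will show that $\min_{\mathcal K}f\le3r/16$, that any point with $f\le r/4$ gives a good step, and that sampling finds such a point.

### 4.1 Two inequalities

Let $Y=V^{-1/2}WV^{-1/2}$, and define the norm $[F]=r\|F\|+\sqrt r\,\|F\|_F$.

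**Lemma 4.** For every symmetric $F$,
$$|\langle F,x-s\rangle-\langle F,Y-Y^{-1}\rangle|\le4\eta[F],\qquad|\langle F,x-s\rangle|\le3[F].$$
Moreover, $\|x\|_F,\|s\|_F\le e^\eta(D+\sqrt D)$.

*Proof.* Let $\lambda_i$ be the eigenvalues of $Y$, and let $p_i=\lambda_i+1/\lambda_i-2$. Then $\sum_ip_i=D$.

If $\lambda_i\le1$, then $(1-\lambda_i)^2=\lambda_ip_i\le p_i$. If $\lambda_i\ge1$, then $\lambda_i-1=p_i+(1-1/\lambda_i)\le p_i+\sqrt{p_i}$. By symmetry,
$$|\lambda_i^{\pm1}-1|\le p_i+\sqrt{p_i}.$$
Working in the eigenbasis of $Y$ gives
$$|\langle F,Y^{\pm1}-I\rangle|\le[F],\qquad\|Y^{\pm1}-I\|_F\le D+\sqrt D .$$

Now $x=V^{1/2}(Y-I)V^{1/2}$ and $s=V^{-1/2}(Y^{-1}-I)V^{-1/2}$. Since $\|V^{\pm1/2}-I\|\le e^{\eta/2}-1$,
$$[V^{\pm1/2}FV^{\pm1/2}-F]\le(e^\eta-1)[F]\le2\eta[F].$$
All the claims follow. ∎

**Lemma 5.** For $u,v\succeq0$ and $w=w(u,v)$,
$$\Gamma=2\operatorname{tr}(u+v)-\langle w,u-v\rangle+\langle u,v\rangle, \tag{7}$$
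$$\langle w,x-s\rangle\ge D+\|w\|_F^2-\Gamma. \tag{8}$$

*Proof.* Since $P+Q=\mathrm{Id}$,
$$\langle w,u-v\rangle=\langle g,u-v\rangle-\|Pu\|_F^2-\|Qv\|_F^2+\langle u,v\rangle .$$
This gives (7).

Next, $P(w+u-x)=0$ and $Q(v-w-s)=0$. So $\langle w+u-x,\ v-w-s\rangle=0$. Expanding, and using $\langle x,s\rangle=-D$, gives
$$\langle w,x-s\rangle=D+\|w\|_F^2+\langle w,u-v\rangle-\langle u,v\rangle+\langle u,s\rangle+\langle v,x\rangle .$$
By (6), the last two terms sum to at least $-2\operatorname{tr}(u+v)$. Now use (7). ∎

### 4.2 A good correction exists

**Lemma 6.** Some $(u,v)\in\mathcal K$ has $\|w\|\le3$ and $\Gamma\le0$. Hence $\min_{\mathcal K}f\le3r/16$.

*Proof.* Apply Brouwer's theorem to the map
$$z\mapsto\operatorname{proj}_{\mathcal K}\big(z-(3I-w(z),\,3I+w(z))\big)$$
on $\mathcal K$. Let $(u,v)$ be a fixed point, and fix $w=w(u,v)$. Then $(u,v)$ minimizes over $\mathcal K$ the linear function
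$$(u',v')\mapsto\langle3I-w,u'\rangle+\langle3I+w,v'\rangle .$$

With $\beta=\max\{3,\|w\|\}$, this function equals
$$\langle\beta I-w,u'\rangle+\langle\beta I+w,v'\rangle-(\beta-3)\operatorname{tr}(u'+v').$$
Both inner products are nonnegative. The minimum is $-12r(\beta-3)$, attained at zero if $\beta=3$ and on an extreme eigenvector of $w$ otherwise.

Write $\theta=\operatorname{tr}(u+v)$. Since $(u,v)$ is a minimizer,
$$wu=\beta u,\qquad wv=-\beta v,\qquad\text{and}\qquad\theta=12r\ \text{ if }\beta>3.$$
In particular $\langle u,v\rangle=0$, and (7) gives $\Gamma=-(\beta-2)\theta\le0$.

By (8) and Lemma 4,
$$(\beta-2)\theta\le3r\beta+3\sqrt r\,\|w\|_F-\|w\|_F^2\le(3\beta+\tfrac94)r<12(\beta-2)r,$$
where the last step uses $\beta\ge3$. So $\theta<12r$, which forces $\beta=3$. ∎

### 4.3 An approximate minimizer makes progress

**Lemma 7.** Suppose $(u,v)\in\mathcal K$ has $f(u,v)\le r/4$. Put
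$$\tau=\|w\|+4,\qquad H=w/\tau,\qquad V'=V^{1/2}e^{\eta H}V^{1/2}.$$
Then $D(V',W)\le(1-2^{-13})r$ and $d(V,V')\le2\sqrt r$.

*Proof.* The hypothesis says $-\Gamma\ge\frac r{16}(\tau-4)-\frac r4=\frac{\tau r}{16}-\frac r2$. Dividing (8) by $\tau\ge4$ gives
$$\langle H,x-s\rangle\ge\frac{D-r/2}\tau+4\|H\|_F^2+\frac r{16}. \tag{9}$$

Since $\|H\|\le1$, we have $e^{\pm\eta H}\preceq I\pm\eta H+\eta^2H^2$. Therefore
$$\begin{aligned}
D(V',W)&=\langle e^{-\eta H},Y\rangle+\langle e^{\eta H},Y^{-1}\rangle-2n\\
&\le D-\eta\langle H,Y-Y^{-1}\rangle+\eta^2\langle H^2,Y+Y^{-1}\rangle .
\end{aligned}$$

The matrix $Y+Y^{-1}-2I$ is positive semidefinite with trace $D$. So $\langle H^2,Y+Y^{-1}\rangle\le2\|H\|_F^2+r$. Also $[H]\le\frac32r+\frac12\|H\|_F^2$. Lemma 4 and (9) now give
$$\begin{aligned}
D(V',W)&\le D-\eta\big(\langle H,x-s\rangle-7\eta r-4\eta\|H\|_F^2\big)\\
&\le D-\frac\eta\tau\Big(D-\frac r2\Big)-\frac{\eta r}{32}.
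\end{aligned}$$
For fixed $\tau$, the last expression increases with $D$. At $D=r$ it is at most $(1-\eta/32)r$, which proves the first claim.

Finally, $d(V,V')\le d(V,W)+d(W,V')\le2\sqrt r$. ∎

### 4.4 Finding the correction by sampling

**Lemma 8.** Let $P=P_{\widetilde W}$ be held by the structure of Theorem 1. Let $1\le R\le n$ and $r\le12R$. A point of $\mathcal K$ with $f\le r/4$ can be found in expected time $O^*(K_R)$, where
$$K_R=mn^2+R\,(m^2+mnR+n^{9/4}).$$

*Proof.* Let $y=y_+-y_-$, where $y_\pm\succeq0$ and $\operatorname{tr}(y_++y_-)=r/16$. The function
$$\phi=\Gamma(u,v)+\langle y,w(u,v)\rangle$$
is convex–concave, and its maximum over $y_\pm$ is $f(u,v)$. Its gradients are
$$\nabla_u\phi=2I-g+P(2u-y),\qquad\nabla_v\phi=2I+g+(2v+y)-P(2v+y),$$
$$\nabla_{y_\pm}\phi=\pm\big(g+v-P(u+v)\big).$$

We keep $g$ exact and estimate the three applications of $P$ by Theorem 1(b), with $q=\lceil nR\rceil$. Each argument has Frobenius norm at most its trace norm, which is $O(r)$.

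Add a scalar slack block to $\mathcal K$, and rescale both domains to trace one. Rescaling multiplies the gradients by $O(r)$. Since $\|PF\|\le\|F\|_F\le\|F\|_1$, Fact D applies with
$$L=O(r^2),\qquad\sigma^2=O(r^4\log^2n/R).$$
After $T$ iterations the expected gap is
$$O\Big(\frac{r^2\log n}T+r^2\sqrt{\frac{\log^3n}{RT}}\Big).$$
This is at most $r/32$ when $T$ is a large enough constant times $R\log^3n$.

The gap bounds $f-\min_{\mathcal K}f$. By Markov's inequality and Lemma 6, the output has $f\le3r/16+r/16=r/4$ with probability at least $1/2$. Evaluate $f$ with exact queries, and repeat until this holds.

Each iteration costs $O^*(m^2+mnR+n^{9/4})$, and each exact evaluation costs $O^*(mn^2+n^{9/4})$. ∎

## 5. Proof of Theorem 2

### 5.1 Following the central path

Let $\mathcal L=\operatorname{span}\{A_i\}$. Suppose we have a primal feasible $X^0\succ0$ and a dual slack $S^0\succ0$, meaning $S^0\in\mathcal L-C$. For every $t>0$ there is then a unique central pair
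$$X_t\in X^0+\mathcal L^\perp,\qquad S_t\in S^0+\mathcal L,\qquad X_t,S_t\succ0,\qquad X_tS_t=tI.$$
Put $W_t=X_t/\sqrt t$, so that $W_t^{-1}=S_t/\sqrt t$.

Expanding $\langle X_t-X_{t'},S_t-S_{t'}\rangle=0$ gives Permenter's identity [9]:
$$D(W_t,W_{t'})=\frac{n(t+t')}{\sqrt{tt'}}-2n=2n\Big(\cosh\frac{\ln(t/t')}2-1\Big). \tag{10}$$

**Lemma 9.** Let $1\le R\le n$ and $t'=te^{-\sqrt{R/n}}$. If $D(V,W_t)\le1$, then $D(V,W_{t'})\le12R$.

*Proof.* Write $W=W_t$ and $W'=W_{t'}$. By (10) and $\cosh z-1\le z^2$ for $|z|\le1$, we have $D(W,W')\le R$.

For any positive definite $A$ and $B$,
$$D(A,B)=\|A^{-1/2}(B-A)B^{-1/2}\|_F^2,\qquad\|A^{-1/2}B^{1/2}\|^2\le D(A,B)+2.$$
Splitting $W'-V=(W'-W)+(W-V)$ therefore gives
$$\begin{aligned}
\sqrt{D(V,W')}&\le\|V^{-1/2}W^{1/2}\|\sqrt{D(W,W')}+\sqrt{D(V,W)}\,\|W^{1/2}W'^{-1/2}\|\\
&\le\sqrt{3R}+\sqrt{R+2}\le\sqrt{12R}.\qquad∎
\end{aligned}$$

**Proposition 10.** Suppose we are given $X^0$, $S^0$ and $V$ with $D(V,W_1)\le1$. For $1\le R\le n$ and $0<t_*\le1/2$, we can compute a feasible pair $X,S\succ0$ with $\langle X,S\rangle\le4nt_*$ in expected time
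$$O^*\big((N+\sqrt{n/R}\;K_R)\log(1/t_*)\big).$$

*Proof.* Initialize the data structure at $V$ with $\varepsilon=\eta$, and set $t=1$. While $t>t_*$, run the following phase.

1. Set $t\leftarrow te^{-\sqrt{R/n}}$ and $r\leftarrow12R$.
2. While $r>1/20$: call Update$(V)$, replace $V$ by the matrix $V'$ from Lemmas 8 and 7 with target $W_t$, and set $r\leftarrow(1-2^{-13})r$.

*The setting of Section 4 applies.* After each Update, change coordinates by
$$X\mapsto\widetilde W^{-1/2}X\widetilde W^{-1/2},\qquad S\mapsto\widetilde W^{1/2}S\widetilde W^{1/2}.$$
The matrices $V$ and $W_t$ transform like $X$. In these coordinates $e^{-\eta}I\preceq V\preceq e^\eta I$, and $P=P_{\widetilde W}$ projects onto $\mathcal L$. Moreover,
$$Px=P(X^0/\sqrt t-V),\qquad Qs=Q(S^0/\sqrt t-V^{-1}).$$
So two exact queries compute $g$. We transform $V'$ back after the step.

By Lemmas 9 and 7, the invariant $D(V,W_t)\le r$ holds throughout.

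*Output.* At the end, call Update once more. In the resulting coordinates, set
$$X=\sqrt t\,(V+Px),\qquad S=\sqrt t\,(V^{-1}+Qs).$$
Then $PX=PX_t$ and $QS=QS_t$, so both affine constraints hold. Since $D\le1/20$, Lemma 4 gives $\|x\|_F,\|s\|_F<1/2$. Hence $X/\sqrt t$ and $S/\sqrt t$ have spectra in $(0,2)$, and $\langle X,S\rangle\le4nt$. Transforming back preserves feasibility and the gap.

*Time.* There are $O(\sqrt{n/R}\log(1/t_*))$ phases. Each has $O(\log n)$ steps, of expected cost $O^*(K_R)$ apart from the updates.

Within a phase, $r$ decreases geometrically. By Lemma 7, the iterates travel a distance $O(\sqrt R)$ per phase, so
$$\ell=O(\sqrt n\log(1/t_*)).$$
By Theorem 1, the updates cost $O^*(N\log(1/t_*))$ in total, plus $O^*(mn^2+n^{9/4})=O^*(K_R)$ per step. ∎

### 5.2 Initialization and accuracy

We use the standard embedding from [2, 3]. Let $\delta_0=\min\{\delta,1/(2n+1)\}$. Let $C_0=C/\|C\|$, or $C_0=0$ if $C=0$. Consider the SDP of order $n+2$ with data
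$$\bar A_i=\operatorname{diag}(A_i,\,0,\,b_i/\rho-\operatorname{tr}A_i)\quad(i\le m),\qquad\bar A_{m+1}=\operatorname{diag}(I_n,1,0),$$
$$\bar b=(b/\rho,\ n+1),\qquad\bar C=\operatorname{diag}(\delta_0C_0,\,0,\,-1).$$
Its constraint matrices are linearly independent. With $E=\operatorname{diag}(\delta_0C_0,0,0)$, the matrices $X^0=I$ and $S^0=\bar A_{m+1}-\bar C=I-E$ are strictly feasible.

We have $\langle X_1-I,S_1-S^0\rangle=0$, and the leading $n\times n$ block of $X_1$ has trace at most $n+1$. Hence
$$D(I,W_1)=-\langle X_1-I,S_1-I\rangle=\langle X_1-I,E\rangle\le(2n+1)\delta_0\le1.$$

Apply Proposition 10 with $V=I$ and $t_*=\delta_0^2/(4(n+2))$. It returns a feasible $\bar X$ whose value is within $\delta_0^2$ of optimal. Let $X$ be $\rho$ times its leading block, and let $\theta\ge0$ be its last diagonal entry.

If $X^*$ is optimal for the original SDP, then $\operatorname{diag}(X^*/\rho,\ n+1-\operatorname{tr}X^*/\rho,\ 0)$ is feasible for the embedding. Therefore
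$$\frac{\delta_0}\rho\langle C_0,X\rangle-\theta\ge\frac{\delta_0}\rho\langle C_0,X^*\rangle-\delta_0^2 .$$
Since $\theta\ge0$, this proves the objective guarantee. It also gives
$$\theta\le\delta_0^2+\delta_0(n+1)+\delta_0n\le4n\delta.$$
The constraints of the embedding say that $\langle A_i,X\rangle-b_i=\theta(\rho\operatorname{tr}A_i-b_i)$. Summing absolute values proves the feasibility guarantee.

### 5.3 The running time

Choose
$$R=\min\{\sqrt n,\ n^2/m,\ m/n^{1/4}\},$$
which is at least $1$ because $1/4\le\mu\le2$. Then $K_R=O(mn^2)$, and
$$\sqrt{n/R}\;mn^2=\max\{mn^{9/4},\ (mn)^{3/2},\ \sqrt m\,n^{21/8}\}.$$
The first term is at most $N$. So is the second, because
$$\Big(\mu+2+\frac{\mu^2}8\Big)-\frac32(\mu+1)=\frac{(2-\mu)^2}8\ge0.$$

Finally, $\log(1/t_*)=O(\log(n/\delta))$. Proposition 10 now gives the time bound of Theorem 2. ∎

## References

1. Z. Song, X. Yang, Y. Yang, L. Zhang. *Sketching meets differential privacy: fast algorithm for dynamic Kronecker projection maintenance.* ICML 2023; arXiv:2210.11542, revised version.
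2. H. Jiang, T. Kathuria, Y. T. Lee, S. Padmanabhan, Z. Song. *A faster interior point method for semidefinite programming.* FOCS 2020; arXiv:2009.10217.
3. B. Huang, S. Jiang, Z. Song, R. Tao, R. Zhang. *Solving SDP faster: a robust IPM framework and efficient implementation.* FOCS 2022; arXiv:2101.08208.
4. Z. Song, R. Zhang. *A matrix Lee–Sidford barrier and faster semidefinite programming.* arXiv:2611.30757.
5. OpenAI. *An upper bound of 9/4 for the matrix multiplication exponent.* Preprint, 2026.
6. P. Uznański. *Rectangular matrix multiplication from polynomial products.* arXiv:2610.10494.
7. M. B. Cohen, Y. T. Lee, Z. Song. *Solving linear programs in the current matrix multiplication time.* STOC 2019; arXiv:1810.07896.
8. D. Gross. *Recovering low-rank matrices from few coefficients in any basis.* IEEE Transactions on Information Theory, 2011.
9. F. Permenter. *A geodesic interior-point method for linear optimization over symmetric cones.* arXiv:2008.08047.
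10. M. Grigoriadis, L. Khachiyan. *A sublinear-time randomized approximation algorithm for matrix games.* Operations Research Letters, 1995.
11. A. Juditsky, A. Nemirovski, C. Tauvel. *Solving variational inequalities with stochastic mirror-prox algorithm.* Stochastic Systems, 2011; arXiv:0809.0815.
12. R. Bhatia. *Matrix Analysis.* Springer, 1997.
13. J. Tropp. *The expected norm of a sum of independent random matrices: an elementary approach.* High Dimensional Probability VII, 2016.
14. N. Ailon, B. Chazelle. *The fast Johnson–Lindenstrauss transform and approximate nearest neighbors.* SIAM Journal on Computing, 2009.
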